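\documentclass[a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand\Hom{\operatorname{Hom}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\FPdim{\operatorname{FPdim}}
\newcommand\id{{\operatorname{id}}}
\newcommand\ev{{\operatorname{ev}}}
\newcommand\coev{{\operatorname{coev}}}
\newcommand\rev{{\operatorname{rev}}}
\newcommand\one{\mathbf{1}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\Fb{\overline{\mathbb{F}}_5}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\bA{\overline{\mathcal{A}}}
\newcommand\bF{\overline{\mathcal{F}}}

\newtheoremstyle{stmt}{}{}{\itshape}{}{\scshape}{~--}{ }{}
\newtheoremstyle{rmrk}{}{}{}{}{\scshape}{~--}{ }{}
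\theoremstyle{stmt}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\theoremstyle{rmrk}
\newtheorem{Rem}[lem]{Remark}

\numberwithin{equation}{section}

\title[Lifting fusion categories]
{Lifting fusion categories -- A counterexample in characteristic five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Etingof, Nikshych and Ostrik asked whether every fusion category in positive
characteristic can be lifted to characteristic zero. We show that the answer is
negative. More precisely, we exhibit a commutative fusion ring of rank~$16$
which is the Grothendieck ring of a fusion category in characteristic~$5$, and
in no other characteristic.
\end{abstract}

\maketitle

\section*{Introduction}

Throughout the paper the letter $k$ stands for an algebraically closed field,
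whose characteristic is arbitrary unless it is specified.

A familiar way of proving a theorem in characteristic~$p$ is to lift the objects
at hand to characteristic zero. Etingof and Gelaki~\cite{EG} showed that this can
be done for semisimple cosemisimple Hopf algebras. Their result was extended by
Etingof, Nikshych and Ostrik~\cite[Sect.~9]{ENO}: a fusion category whose global
dimension is non-zero in~$k$ has a unique lifting to the ring of Witt vectors
of~$k$. Etingof~\cite{Et} later proved that the generic fibre of this lifting
determines the original category.

When the global dimension vanishes, the cohomological argument behind these
theorems breaks down. The standard examples lift nevertheless. This is clear for
the category of vector spaces graded by a finite group of order divisible by~$p$.
It is also true of the Verlinde category $\mathrm{Ver}_p$, which governs all
symmetric fusion categories in characteristic~$p$ by a theorem of
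Ostrik~\cite{Os}. For $p \geq 5$ its symmetric braiding does not lift to a
symmetric braiding, but the category itself lifts to a ramified extension of the
Witt vectors, where it becomes a category attached to quantum $\mathfrak{sl}_2$.
One is thus led to the following question, which goes back
to~\cite[Sect.~9]{ENO} (see also~\cite[Sect.~9.16]{EGNO}): \emph{can every fusion
category in positive characteristic be lifted to characteristic zero?} A weaker
form of the question asks whether its Grothendieck ring, at least, is that of a
fusion category in characteristic zero. As far as we know, both have remained
open.

Our purpose is to answer the two questions in the negative. Consider the
commutative ring
\[
R_n = \Z[t, y_1, \ldots, y_n] \, \big/ \,
\bigl( \, t^2 = 1 + t \, , \;\; y_i^2 = 1 + y_i + t y_i \;\; (1 \leq i \leq n) \, \bigr) \, ,
\]
with the basis formed by the $2^{n+1}$ square-free monomials.
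Theorem~\ref{thm-main} states that, for $n \geq 3$, \emph{the ring $R_n$ is the
Grothendieck ring of a fusion category over~$k$ if and only if $k$ has
characteristic~$5$}. In particular there is a fusion category with $16$ simple
objects which has no lifting, however much ramification is allowed.

The mechanism is easy to describe. The complex fusion category of type~$E_8$
contains the Fibonacci category as a central subcategory. Two copies of it can be
glued along this subcategory, provided that they induce opposite braidings on it;
three copies cannot, since the Fibonacci braiding is not symmetric. Modulo~$5$
the category of type~$E_8$ stays semisimple while the Fibonacci braiding becomes
symmetric, and then any number of copies can be glued.

Section~\ref{sec-prelim} fixes the vocabulary and contains two elementary lemmas
on Fibonacci categories.

In Section~\ref{sec-E8} we recall the category of type~$E_8$, whose existence was
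established by Izumi~\cite{Iz} in the language of subfactors, and which we use in
the form given by Kirillov and Ostrik~\cite{KO}. We then reduce it modulo~$5$.
This category comes from a conformal embedding; we note that other conformal
embeddings were recently used by Lin and Zheng~\cite{LZ} to produce a complex
fusion category without pivotal structure.

The gluing is carried out in Section~\ref{sec-gluing}. It is an instance of the
well-known tensor product over a symmetric category (see~\cite{DNO}), but its
semisimplicity has to be checked, since the usual argument requires a non-zero
global dimension.

In Section~\ref{sec-obstruction} we start from an arbitrary fusion category with
Grothendieck ring~$R_n$, where $n \geq 3$, and we prove that its Fibonacci
subcategory has a symmetric braiding. No classification result and no pivotal
structure are needed for this. The conclusions are drawn in
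Section~\ref{sec-main}.

\section{Preliminaries}\label{sec-prelim}

Our reference for tensor categories is~\cite{EGNO}. We treat monoidal categories
as strict, and we often write $VW$ for~$V \otimes W$, and $1_V$ or~$1$ for an
identity morphism.

\subsection{Categorifications and liftings}\label{subsec-lifting}

A \emph{fusion category} over~$k$ is a semisimple rigid $k$-linear monoidal
category with finite-dimensional spaces of morphisms, finitely many simple
objects up to isomorphism, and simple unit~$\one$. Its Grothendieck
ring~$\Gr(\cC)$ comes with the basis of simple objects. Given a ring~$R$ with a
basis, a \emph{categorification} of~$R$ is a fusion category~$\cC$ together with
an isomorphism $\Gr(\cC) \cong R$ matching the bases.

Once bases are chosen in the multiplicity spaces, the associativity constraint
of~$\cC$ is a family of invertible matrices subject to the pentagon and triangle
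equations. Let $\Lambda$ be an integral domain of characteristic zero with a
homomorphism $\Lambda \to k$. A \emph{lifting} of~$\cC$ to~$\Lambda$ is a
solution of these equations over~$\Lambda$ whose image in~$k$ defines~$\cC$.
Rigidity amounts to the non-vanishing of certain matrix entries, so it is
inherited by the solution over the field of fractions of~$\Lambda$. Hence a
lifting of~$\cC$ provides a categorification of~$\Gr(\cC)$ in characteristic
zero.

\subsection{Centres}\label{subsec-centres}

Let $\cS$ be a fusion subcategory of a fusion category~$\cC$. A
\emph{half-braiding} of an object $P \in \cC$ with~$\cS$ is a family of
isomorphisms $e_{P,S} : PS \to SP$, natural in $S \in \cS$, such that
\[
e_{P, ST} = (1_S \otimes e_{P,T}) \, (e_{P,S} \otimes 1_T) \, .
\]
The objects equipped with a half-braiding, and the morphisms commuting with the
half-braidings, form the \emph{relative centre}~$\cZ_\cS(\cC)$;
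see~\cite{Maj, GNN}. It is a monoidal category, with
\begin{equation}\label{eq-product}
e_{PQ, S} = (e_{P,S} \otimes 1_Q) \, (1_P \otimes e_{Q,S}) \, .
\end{equation}
It contains the usual centre $\cZ(\cS) = \cZ_\cS(\cS)$ as a full subcategory. If
$P \in \cZ_\cS(\cC)$ and $Z \in \cZ(\cS)$, then $e_{P,Z}$ is a morphism
of~$\cZ_\cS(\cC)$: this is the naturality of~$e_{P,-}$ with respect to the
morphisms~$e_{Z,S}$. For $P \in \cZ(\cS)$ we recover the braiding of~$\cZ(\cS)$.

By a \emph{central structure} on~$\cS \subset \cC$ we mean a lift of the
inclusion to a tensor functor $\cS \to \cZ(\cC)$. In other words, it is a family
of isomorphisms $\sigma_{S,V} : SV \to VS$, for $S \in \cS$ and $V \in \cC$,
which is natural and multiplicative in each variable. It restricts to a braiding
on~$\cS$.

\subsection{Frobenius--Perron dimensions}\label{subsec-FP}

The centre of a fusion category is a finite tensor category, which need not be
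semisimple in positive characteristic. A \emph{tensor subcategory} of a finite
tensor category is a full subcategory containing~$\one$ and closed under direct
sums, subquotients, tensor products and duals. Two objects of a braided category
\emph{centralize} each other if their double braiding is the identity; we
write~$\cD'$ for the tensor subcategory of objects centralizing a tensor
subcategory~$\cD$. We shall use the following results, which hold in any
characteristic.

\begin{itemize}
\item[(D1)] A tensor subcategory $\cD$ of a finite tensor category~$\cE$
satisfies $\FPdim \cD \leq \FPdim \cE$, with equality only if $\cD = \cE$. If
there is a surjective tensor functor $\cE \to \cD$ between finite tensor
categories, then $\FPdim \cD \leq \FPdim \cE$, with equality only if the functor
is an equivalence \cite[Sect.~6.2--6.3]{EGNO}.

\item[(D2)] If $\cS$ is a fusion category and $\cD$ a tensor subcategory
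of~$\cZ(\cS)$, then
\[
\FPdim \cD \cdot \FPdim \cD' = \FPdim \cZ(\cS) = (\FPdim \cS)^2 \, .
\]
The first equality is Shimizu's formula \cite[Sect.~4]{Sh} for the non-degenerate
braided category~$\cZ(\cS)$; the second one is \cite[Th.~7.16.6]{EGNO}.
\end{itemize}

\subsection{Fibonacci categories}

A \emph{Fibonacci category} is a fusion category~$\cF$ with two simple objects
$\one$ and~$\tau$, such that $\tau \otimes \tau \cong \one \oplus \tau$. The next
two lemmas are well known. We prove them in order to make it plain that they
require no assumption on~$k$.

\begin{lem}\label{lem-auto}
Every tensor autoequivalence of~$\cF$ is monoidally isomorphic to the identity.
The only half-braiding of~$\one$ with~$\cF$ is the trivial one.
\end{lem}

\begin{proof}
Choose non-zero morphisms $\ev : \tau\tau \to \one$ and $m : \tau\tau \to \tau$,
and let $m' : \tau \to \tau\tau$ satisfy $m m' = 1$. Let $\Phi$ be a tensor
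autoequivalence. An isomorphism $u : \Phi(\tau) \to \tau$ allows us to let $\Phi$
act on the morphisms between tensor powers of~$\tau$, compatibly with composition
and tensor product. It multiplies each of $\ev$, $m$, $m'$ by a scalar. After
rescaling~$u$ we may assume that $m$ is fixed, and then so is~$m'$.

Since $\ev$ is a duality pairing, the morphism
$(1 \otimes \ev)(m' \otimes 1) : \tau\tau \to \tau$ is non-zero. It is a
multiple of~$m$, so it is fixed, and therefore $\ev$ is fixed as well. As
$(\ev, m) : \tau\tau \to \one \oplus \tau$ is an isomorphism, this means that the
natural isomorphism $\Phi \cong \id$ defined by~$u$ is monoidal.

A half-braiding of~$\one$ is a monoidal automorphism of the identity functor. It
acts on~$\tau$ by a non-zero scalar~$\lambda$, and naturality with respect to~$m$
gives $\lambda^2 = \lambda$.
\end{proof}

\begin{lem}\label{lem-symmetric}
If $\cF$ has a symmetric braiding, then $k$ has characteristic~$5$.
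\end{lem}

\begin{proof}
We use the traces defined by the symmetric structure. The dimension $d \in k$
of~$\tau$ satisfies $d^2 = 1 + d$. The symmetry of~$\tau\tau$ has trace~$d$, and
it acts on the summands $\one$ and~$\tau$ by signs $\alpha$ and~$\beta$. Thus
$d = \alpha + \beta d$. This excludes $\beta = 1$, so that $2d = \alpha$. Now
$1 = 4d^2 = 4 + 2\alpha$. Squaring the equality $2\alpha = -3$, we obtain
$5 = 0$.
\end{proof}

\section{Results for the category of type $E_8$}\label{sec-E8}

In this section we construct a categorification of~$R_1$ in characteristic~$5$
whose Fibonacci subcategory is central and symmetric.

\subsection{The complex category}\label{subsec-complex}

Set $z = e^{\pi i/60}$, $q = z^2$ and $[m] = (q^m - q^{-m})/(q - q^{-1})$. Let
$\cE$ be the modular category of~$\mathfrak{sl}_2$ at level~$28$. Its simple
objects are $V_0, \ldots, V_{28}$, and the twist of~$V_m$ is $z^{m(m+2)}$. We
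need the following known facts.

\begin{itemize}
\item[(E1)] The object $A = V_0 \oplus V_{10} \oplus V_{18} \oplus V_{28}$ is a
connected \'etale algebra in~$\cE$. The category~$\cA$ of $A$-modules is a fusion
category with simple objects $a_0 = \one, a_1, \ldots, a_7$. The free module
on~$V_1$ is $X = a_1$, and $X \otimes a_i$ is the sum of the neighbours of~$a_i$
in the graph
\[
\begin{array}{ccccccccccccc}
a_0 & - & a_1 & - & a_2 & - & a_3 & - & a_4 & - & a_5 & - & a_6 \\
 & & & & & & & & | & & & & \\
 & & & & & & & & a_7 & & & &
\end{array}
\]
The local modules form a Fibonacci subcategory~$\cF$, with $\tau = a_6$. It is a
ribbon category whose twist is induced by that of~$\cE$. See
\cite[Sect.~1 and~6]{KO}.

\item[(E2)] There is a braided equivalence
$\cE \boxtimes \cF^{\rev} \cong \cZ(\cA)$ under which the forgetful functor is
the free module functor on the first factor and the inclusion on the second
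one~\cite[Cor.~3.30]{DMNO}.
\end{itemize}

Let us spell out what we shall use. By~(E1) the free module on~$V_m$ is~$a_m$ for
$m \leq 4$; it is $a_5 \oplus a_7$ for $m = 5$, and $a_4 \oplus a_6$ for $m = 6$.
Put $Y = a_2$. Computing $XX\tau$ on the graph, and recalling that free modules
are central and that $V_2 V_2 \cong V_0 \oplus V_2 \oplus V_4$, we find
\begin{equation}\label{eq-rules}
Y\tau \cong \tau Y \cong a_4 \, , \qquad YY \cong \one \oplus Y \oplus \tau Y \, .
\end{equation}
Thus $\one$, $\tau$, $Y$, $\tau Y$ span a fusion subcategory with Grothendieck
ring~$R_1$.

The object~$X$ inherits from~$V_1$ a self-duality $\ev : XX \to \one$,
$\coev : \one \to XX$ with $\ev \circ \coev = -[2]$. By~(E2) it has a
half-braiding $c_V : XV \to VX$ with all of~$\cA$, and $c_X$ is given by the
Kauffman relation
\begin{equation}\label{eq-kauffman}
c_X^{\pm 1} = z^{\pm 1} \, 1_{XX} + z^{\mp 1} \, \coev \circ \ev \, .
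\end{equation}
Fact~(E2) also provides a central structure~$\sigma$ on $\cF \subset \cA$. Since
the two factors of $\cE \boxtimes \cF^{\rev}$ centralize each other, we have
\begin{equation}\label{eq-sigma}
\sigma_{S,X} = c_S^{-1} \qquad (S \in \cF) \, .
\end{equation}
Finally $\tau$ occurs in the free module on~$V_6$, so its twist is
$z^{48} = e^{4\pi i/5}$. It follows that $\sigma_{\tau,\tau}^2$ acts on each of
the two summands of~$\tau\tau$ by a fifth root of unity.

\subsection{An integral form}

By Chevalley's extension theorem there is a valuation ring $\cO$ of~$\C$ with
residue field~$\Fb$. The image of~$q^2$ in~$\Fb$ has order~$6$. Consequently
\begin{equation}\label{eq-units}
[1], [2], [3], [4], [5] \in \cO^\times \, .
\end{equation}

For each oriented edge $(i,j)$ of the graph, choose a non-zero morphism
$v_{ij} : a_j \to X a_i$. To a path $\gamma$ of length~$m$ from the vertex~$0$ to
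the vertex~$i$ we attach a morphism $v_\gamma : a_i \to X^{\otimes m}$, which is
the identity for $m = 0$ and is defined in general by
\[
v_{\gamma j} = (1_X \otimes v_\gamma) \, v_{ij} \, .
\]
Here $\gamma j$ is the path $\gamma$ followed by the edge~$(i,j)$. The $v_\gamma$
decompose $X^{\otimes m}$ into a direct sum of simple objects. Hence the
morphisms $f : X^{\otimes m} \to X^{\otimes l}$ correspond bijectively to the
matrices $(f_{\gamma' \gamma})$ indexed by the pairs of paths of lengths $l$
and~$m$ with the same end, by the rule
$f v_\gamma = \sum_{\gamma'} f_{\gamma'\gamma} \, v_{\gamma'}$. We call $f$
\emph{integral} when its matrix has entries in~$\cO$.

Integral morphisms are closed under composition and $\cO$-linear combinations.
Moreover $1_X \otimes f$ is integral whenever $f$~is, since
$(1_X \otimes f) v_{\gamma j} = \sum_{\gamma'} f_{\gamma'\gamma} \, v_{\gamma' j}$.

The computation in the next proof is the one by which Etingof and
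Ostrik~\cite{EO} describe module categories over quantum~$SL_2$ in terms of
graphs.

\begin{lem}\label{lem-cups}
The morphisms $v_{ij}$ can be chosen so that $\ev \otimes 1_{X^{\otimes m}}$ and
$\coev \otimes 1_{X^{\otimes m}}$ are integral for all $m \geq 0$.
\end{lem}

\begin{proof}
Define scalars $E_{ij}$ and $C_{ij}$ by
\[
(\ev \otimes 1_{a_i}) (1_X \otimes v_{ij}) \, v_{ji} = E_{ij} \, 1_{a_i} \, ,
\qquad
\coev \otimes 1_{a_i} = \sum_j C_{ij} \, (1_X \otimes v_{ij}) \, v_{ji} \, ,
\]
where $j$ runs over the neighbours of~$i$. For a path $\gamma$ ending at~$i$ we
have
\[
(\ev \otimes 1) \, v_{\gamma j l} = \delta_{il} \, E_{ij} \, v_\gamma \, ,
\qquad
(\coev \otimes 1) \, v_\gamma = \sum_j C_{ij} \, v_{\gamma j i} \, .
\]
So it is enough to arrange that all the $E_{ij}$ and $C_{ij}$ lie in~$\cO$.

The identity $(\ev \otimes 1_X)(1_X \otimes \coev) = 1_X$ gives
$C_{ij} E_{ji} = 1$. Put $x_{ij} = E_{ij}/E_{ji}$. Then $x_{ij} x_{ji} = 1$, and
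the identity $\ev \circ \coev = -[2]$ reads
\[
\sum_j x_{ij} = -[2] \qquad \text{for every vertex } i \, .
\]
Let $j_1, \ldots, j_{r+1}$ be the vertices of one of the three arms of the graph,
listed from its free end to the branch vertex $j_{r+1} = 4$. By induction on~$l$,
the relations above yield
\[
x_{j_l \, j_{l+1}} = - \frac{[l+1]}{[l]} \qquad (1 \leq l \leq r) \, .
\]
The arms have lengths $r = 4$, $2$ and~$1$. By~\eqref{eq-units}, every $x_{ij}$
is therefore a unit of~$\cO$.

Multiplying $v_{ij}$ by a scalar multiplies $E_{ij}$ and $E_{ji}$ by this scalar,
and does not affect the other edges. We may thus assume that $E_{ij} = 1$ for one
orientation of each edge. Then all the $E_{ij}$ and $C_{ij}$ are units.
\end{proof}

We make such a choice from now on. The following argument, in which a strand is
passed over an arbitrary morphism, is familiar from the skein theory of the $ADE$
planar algebras; compare~\cite{Bi}.

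\begin{lem}\label{lem-tensor}
The morphisms $c_{X^{\otimes m}}^{\pm 1}$ are integral, and the tensor product of
two integral morphisms is integral.
\end{lem}

\begin{proof}
By Lemma~\ref{lem-cups} and~\eqref{eq-kauffman}, every morphism of the form
$1_{X^{\otimes r}} \otimes c_X^{\pm 1} \otimes 1_{X^{\otimes s}}$ is integral.
The morphisms $c_{X^{\otimes m}}^{\pm 1}$ are composites of these. If
$f : X^{\otimes m} \to X^{\otimes l}$ is integral, then the naturality of~$c$
gives
\[
f \otimes 1_X = c_{X^{\otimes l}} \, (1_X \otimes f) \, c_{X^{\otimes m}}^{-1} \, ,
\]
which is integral. Thus integrality is preserved by tensoring with~$1_X$ on
either side, and we conclude with the identity
$f \otimes g = (f \otimes 1)(1 \otimes g)$.
\end{proof}

\subsection{Reduction modulo $5$}

\begin{prop}\label{prop-reduction}
There is a categorification of~$R_1$ over~$\Fb$ whose Fibonacci subcategory has a
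central structure inducing a symmetric braiding on it.
\end{prop}

\begin{proof}
By Lemma~\ref{lem-tensor}, the objects $X^{\otimes m}$ and the integral morphisms
form an $\cO$-linear monoidal category. Let $\cA_\cO$ be obtained from it by
adjoining finite direct sums and images of idempotents. Extending the scalars
from $\cO$ to~$\C$, we get back~$\cA$. An idempotent matrix over the local
ring~$\cO$ is conjugate to a diagonal one. Hence every object of~$\cA_\cO$ is a
direct sum of objects which we may again call $a_0, \ldots, a_7$, and
$\Hom(a_i, a_j)$ is $\cO$ for $i = j$ and $0$ otherwise. The multiplicities in
$a_i \otimes a_j$ are the same as in~$\cA$. Since $\ev$ and $\coev$ are integral,
$X$ is self-dual in~$\cA_\cO$, and so $\cA_\cO$ is rigid.

Let $\bA$ be the category obtained by reducing the morphisms of~$\cA_\cO$ modulo
the maximal ideal of~$\cO$. By what precedes, it is a fusion category over~$\Fb$
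with the same Grothendieck ring as~$\cA$. Let $\bF$ be its Fibonacci subcategory.

Every object~$V$ of~$\cA_\cO$ is a direct summand of a sum of tensor powers
of~$X$. By Lemma~\ref{lem-tensor} and naturality, $c_V$ is therefore an
isomorphism of~$\cA_\cO$. Let $S \in \cA_\cO$ be isomorphic to a sum of copies of
$\one$ and~$\tau$. By~\eqref{eq-sigma}, $\sigma_{S,X}$ is an isomorphism
of~$\cA_\cO$. So is $\sigma_{S, X^{\otimes m}}$ by multiplicativity, and then
every $\sigma_{S,V}$ by naturality. Thus $\sigma$ reduces to a central structure
on $\bF \subset \bA$.

The morphism $\sigma_{\tau,\tau}^2$ acts on the two summands of~$\tau\tau$ by
fifth roots of unity, and these reduce to~$1$. Hence the braiding of~$\bF$ is
symmetric. By~\eqref{eq-rules}, the subcategory of~$\bA$ spanned by $\one$,
$\tau$, $Y$ and~$\tau Y$ has the required properties.
\end{proof}

\section{Gluing along a symmetric subcategory}\label{sec-gluing}

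The construction of this section works over any field~$k$. We apply it to the
category just obtained.

\begin{prop}\label{prop-gluing}
Let $\cC$ be a fusion category, and let $\cS$ be a fusion subcategory with a
central structure inducing a symmetric braiding on~$\cS$. Assume that there are
objects $P_1 = \one, P_2, \ldots, P_r$ such that the objects $S \otimes P_j$,
with $S$ running over the simple objects of~$\cS$, are the simple objects
of~$\cC$, each listed once. Then for every $n \geq 1$ the ring
\[
\Gr(\cC) \otimes_{\Gr(\cS)} \cdots \otimes_{\Gr(\cS)} \Gr(\cC) \qquad (n \text{ factors}) \, ,
\]
with the basis $[S] \cdot [P_{j_1}] \otimes \cdots \otimes [P_{j_n}]$, has a
categorification over~$k$.
\end{prop}

\begin{proof}
Since $\cS$ is symmetric, the $n$-fold tensor product is a symmetric tensor
functor $T : \cS^{\boxtimes n} \to \cS$. Its right adjoint~$T'$ is lax symmetric
monoidal, so that $B = T'(\one)$ is a commutative algebra in~$\cS^{\boxtimes n}$.
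By rigidity the monad $T'T$ is isomorphic to $B \otimes -$. The functor~$T'$ is
exact, and it is faithful because $T$ is essentially surjective. By Beck's
theorem, $T'$ identifies $\cS$ with the category of left $B$-modules
in~$\cS^{\boxtimes n}$, in such a way that the free module $B \otimes S$
corresponds to~$T(S)$; compare~\cite[Sect.~6]{BN}.

The central structure turns $B$ into a commutative algebra in
$\cZ(\cC^{\boxtimes n})$. Hence the category~$\cC_n$ of left $B$-modules
in~$\cC^{\boxtimes n}$ is monoidal under~$\otimes_B$, and the free module functor
\[
G : \cC^{\boxtimes n} \longrightarrow \cC_n \, ; \quad V \mapsto B \otimes V
\]
is monoidal.

For $J = (j_1, \ldots, j_n)$, put
$P_J = P_{j_1} \boxtimes \cdots \boxtimes P_{j_n}$. By assumption,
$\cC^{\boxtimes n}$ is the direct sum of the left $\cS^{\boxtimes n}$-module
categories $\cS^{\boxtimes n} \otimes P_J$, and each of these is equivalent
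to~$\cS^{\boxtimes n}$. Passing to $B$-modules, we obtain an equivalence of
linear categories
\[
\cC_n \cong \bigoplus_J \, \cS \, ,
\]
under which $G(S \otimes P_J)$ corresponds to the object $T(S)$ of the $J$-th
summand. Thus $\cC_n$ is semisimple, with finitely many simple objects, and its
unit $G(\one)$ is simple. Every object is isomorphic to some~$G(V)$, and
therefore has duals. So $\cC_n$ is a fusion category.

Finally $G$ induces a ring homomorphism $\Gr(\cC)^{\otimes n} \to \Gr(\cC_n)$
whose restrictions to the $n$ copies of the central subring $\Gr(\cS)$ coincide.
It factors through the tensor product over~$\Gr(\cS)$, and it maps the given
basis bijectively onto the classes of simple objects.
\end{proof}

\begin{coro}\label{coro-existence}
If $k$ has characteristic~$5$, then $R_n$ has a categorification over~$k$ for
every $n \geq 1$.
\end{coro}

\begin{proof}
Extend the scalars from $\Fb$ to~$k$ in the category of
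Proposition~\ref{prop-reduction}, and apply Proposition~\ref{prop-gluing} with
$P_1 = \one$ and $P_2 = Y$. The $n$-th tensor power of~$R_1$ over
$\Z[t]/(t^2 - t - 1)$ is~$R_n$.
\end{proof}

\section{An obstruction}\label{sec-obstruction}

We now go in the opposite direction. Let $\cC$ be any categorification of~$R_n$
over~$k$, and let $\cF$ be the Fibonacci subcategory corresponding to $1$
and~$t$. For a subset $I$ of $\{1, \ldots, n\}$, put $y_I = \prod_{i \in I} y_i$,
and let $\cC_I$ be the additive subcategory spanned by the two simple objects of
classes $y_I$ and~$t y_I$. Then $\cC = \bigoplus_I \cC_I$, we have
$\cC_\emptyset = \cF$, and each $\cC_I$ is stable under tensoring with~$\cF$ on
either side.

\subsection{The fusion rules in the relative centre}

Set $\cD = \cZ_\cF(\cC)$, and let $\cD_I$ be the full subcategory of objects
whose underlying object is in~$\cC_I$. A half-braiding with~$\cF$ necessarily
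respects the decomposition of~$\cC$, so that $\cD = \bigoplus_I \cD_I$. Note that
$\cD_\emptyset = \cZ(\cF)$.

\begin{lem}\label{lem-free}
Let $P$ be a simple object of~$\cC$ of class~$y_I$.
\begin{enumerate}
\item[(a)] The object $P$ has a half-braiding with~$\cF$.
\item[(b)] For any such half-braiding, $Z \mapsto Z \otimes P$ is an equivalence
$\cZ(\cF) \to \cD_I$.
\item[(c)] Any two objects of~$\cD$ whose underlying objects have class~$y_I$ are
isomorphic in~$\cD$.
\end{enumerate}
\end{lem}

\begin{proof}
The functors $S \mapsto SP$ and $S \mapsto PS$ induce bijections between the
simple objects of~$\cF$ and those of~$\cC_I$. They are therefore equivalences
$\cF \to \cC_I$.

(a) It follows that there are an autoequivalence~$\Phi$ of~$\cF$ and natural
isomorphisms $e_S : PS \to \Phi(S) P$. There are unique isomorphisms
$J_{S,T} : \Phi(S)\Phi(T) \to \Phi(ST)$ such that
\[
e_{ST} = (J_{S,T} \otimes 1_P) \, (1 \otimes e_T) \, (e_S \otimes 1) \, ,
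\]
and by their uniqueness they make $\Phi$ a tensor functor. By
Lemma~\ref{lem-auto} there is a monoidal isomorphism $u : \Phi \to \id$. Then
$(u_S \otimes 1_P) \, e_S$ is a half-braiding.

(b) The underlying object of an object of~$\cD_I$ may be taken to be $ZP$, with
$Z \in \cF$. Any natural isomorphism $h_S : ZPS \to SZP$ can be written uniquely
as
\[
h_S = (g_S \otimes 1_P) \, (1_Z \otimes e_{P,S}) \, ,
\]
where $g_S : ZS \to SZ$ is a natural isomorphism. Since $e_{P,-}$ is a
half-braiding, $h$ is a half-braiding if and only if $g$~is. In the same way, the
morphisms $ZP \to Z'P$ of~$\cC$ are the $f \otimes 1_P$, and $f \otimes 1_P$
commutes with the half-braidings if and only if $f$~does.

(c) By~(b), such an object is isomorphic to $Z \otimes P$, where the underlying
object of~$Z$ is~$\one$. By Lemma~\ref{lem-auto}, $Z$ is the unit of~$\cZ(\cF)$.
\end{proof}

For each~$i$, choose an object $Y_i$ of~$\cD$ whose underlying object has
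class~$y_i$. The relation $y_i^2 = 1 + (1+t) y_i$ and Lemma~\ref{lem-free} give
an isomorphism
\begin{equation}\label{eq-W}
Y_i \otimes Y_i \cong \one \oplus (W_i \otimes Y_i)
\end{equation}
in~$\cD$, where $W_i$ is an object of~$\cZ(\cF)$ with underlying object
$\one \oplus \tau$.

\subsection{A double braiding}

The commutation of $y_i$ and~$y_j$ has the following consequence, which is the
heart of the matter.

\begin{lem}\label{lem-monodromy}
For $i \neq j$ there are automorphisms $a$ of~$W_i$ and $b$ of~$W_j$
in~$\cZ(\cF)$ such that
\[
e_{W_j, W_i} \, e_{W_i, W_j} = a \otimes b^{-1} \, .
\]
\end{lem}

\begin{proof}
Write $P = Y_i$, $Q = Y_j$, $U = W_i$ and $V = W_j$. Let $\pi : PP \to UP$ and
$\rho : QQ \to VQ$ be the projections given by~\eqref{eq-W}; they are split
epimorphisms of~$\cD$. By Lemma~\ref{lem-free}\,(c) there is an isomorphism
$s : PQ \to QP$ in~$\cD$. Put
\[
s' = (1_Q \otimes s)(s \otimes 1_Q) : PQQ \to QQP \, , \qquad
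s'' = (s \otimes 1_P)(1_P \otimes s) : PPQ \to QPP \, .
\]

The morphisms $1_P \otimes \rho$ and $\rho \otimes 1_P$ are the projections of
$PQQ$ and $QQP$ onto their components in~$\cD_{\{i,j\}}$. Hence $s'$ induces an
isomorphism $PVQ \to VQP$ in~$\cD$. Another such isomorphism is
$(1_V \otimes s)(e_{P,V} \otimes 1_Q)$. By Lemma~\ref{lem-free}\,(b), applied
to~$QP$, the two differ by an automorphism~$b$ of~$V$ in~$\cZ(\cF)$. In other
words,
\begin{equation}\label{eq-b}
(\rho \otimes 1_P) \, s' = (b \otimes s) \, (e_{P,V} \otimes 1_Q) \, (1_P \otimes \rho) \, .
\end{equation}
Similarly, there is an automorphism~$a$ of~$U$ in~$\cZ(\cF)$ such that
\begin{equation}\label{eq-a}
(1_Q \otimes \pi) \, s'' = (e_{Q,U}^{-1} \otimes 1_P) \, (a \otimes s) \, (\pi \otimes 1_Q) \, .
\end{equation}

Consider now the isomorphism $w : PPQQ \to QQPP$ composed of four copies of~$s$.
By the interchange law it has the two expressions
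\[
w = (s' \otimes 1_P)(1_P \otimes s') = (1_Q \otimes s'')(s'' \otimes 1_Q) \, .
\]
We compute $(\rho \otimes \pi) \, w$ from each of them. To this end we set, for
any morphism $f : UV \to VU$ of~$\cF$,
\[
\Theta(f) = (1_V \otimes e_{Q,U}^{-1} \otimes 1_P) \, (f \otimes s) \,
(1_U \otimes e_{P,V} \otimes 1_Q) \, (\pi \otimes \rho) \, .
\]

From the first expression of~$w$, applying \eqref{eq-b} twice and using the
naturality of~$e_{P,-}$ to move~$b$, we get
\[
(\rho \otimes 1_{PP}) \, w
= (b^2 \otimes s'') \, (e_{PP,V} \otimes 1_Q) \, (1_{PP} \otimes \rho) \, .
\]
Compose with $1_{VQ} \otimes \pi$ and apply~\eqref{eq-a}. As $\pi$ is a morphism
of~$\cD$, we have $(1_V \otimes \pi) \, e_{PP,V} = e_{UP,V} \, (\pi \otimes 1_V)$.
Expanding $e_{UP,V}$ by means of~\eqref{eq-product}, we arrive at
\begin{equation}\label{eq-first}
(\rho \otimes \pi) \, w = \Theta\bigl( (b^2 \otimes a) \, e_{U,V} \bigr) \, .
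\end{equation}

From the second expression of~$w$, applying \eqref{eq-a} twice, we get
\[
(1_{QQ} \otimes \pi) \, w
= (e_{QQ,U}^{-1} \otimes 1_P) \, (a^2 \otimes s') \, (\pi \otimes 1_{QQ}) \, .
\]
Compose with $\rho \otimes 1_{UP}$. As $\rho$ is a morphism of~$\cD$, we have
$(\rho \otimes 1_U) \, e_{QQ,U}^{-1} = e_{VQ,U}^{-1} \, (1_U \otimes \rho)$.
Applying~\eqref{eq-b} and expanding~$e_{VQ,U}$, we arrive at
\begin{equation}\label{eq-second}
(\rho \otimes \pi) \, w = \Theta\bigl( e_{V,U}^{-1} \, (a^2 \otimes b) \bigr) \, .
\end{equation}

The map $\Theta$ is injective, since $\pi \otimes \rho$ is an epimorphism, $s$ is
invertible, and tensoring with~$PQ$ is faithful. Comparing \eqref{eq-first}
and~\eqref{eq-second}, and using the naturality of the braiding of~$\cZ(\cF)$, we
obtain
\[
e_{V,U} \, e_{U,V} \, (a \otimes b^2) = a^2 \otimes b \, ,
\]
which is the desired relation.
\end{proof}

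\subsection{Three commuting objects}

\begin{prop}\label{prop-obstruction}
If $n \geq 3$, then $\cF$ has a symmetric braiding.
\end{prop}

\begin{proof}
Let $U_i$ be the composition factor of~$W_i$ in~$\cZ(\cF)$ whose underlying
object contains~$\tau$. The object $\one \oplus \tau$ has no repeated summand, so
an automorphism of~$W_i$ preserves each subobject of~$W_i$, and it acts on the
simple subquotient~$U_i$ by a scalar. By Lemma~\ref{lem-monodromy}, for
$i \neq j$ the double braiding of $U_i$ and~$U_j$ is a scalar~$\lambda$. That of
$U_i^*$ and~$U_j$ is then~$\lambda^{-1}$, so that $U_i \otimes U_i^*$
centralizes~$U_j$.

Let $\cZ_i$ be the tensor subcategory of~$\cZ(\cF)$ generated by
$U_i \otimes U_i^*$. It is contained in the one generated by~$U_i$. Hence $\cZ_i$
and~$\cZ_j$ centralize each other for $i \neq j$. The underlying object of
$U_i \otimes U_i^*$ contains $\tau \otimes \tau$, and in particular~$\tau$. Thus
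the forgetful functor $\cZ_i \to \cF$ is surjective, and (D1) gives
\[
\FPdim \cZ_i \geq \FPdim \cF \, .
\]
By~(D2) we then have $\FPdim \cZ_1' \leq \FPdim \cF$. But $\cZ_1'$ contains both
$\cZ_2$ and~$\cZ_3$. It follows from~(D1) that
\[
\cZ_2 = \cZ_1' = \cZ_3 \, ,
\]
and that the forgetful functor $\cZ_2 \to \cF$ is an equivalence. Since $\cZ_2$
centralizes $\cZ_3 = \cZ_2$, its braiding is symmetric.
\end{proof}

\section{The categorification theorem \& consequences}\label{sec-main}

It remains to put the pieces together.

\begin{thm}[Categorification Theorem]\label{thm-main}
Let $n \geq 3$ and let $k$ be an algebraically closed field. The ring~$R_n$, with
its basis of square-free monomials, is the Grothendieck ring of a fusion category
over~$k$ if and only if $k$ has characteristic~$5$.
\end{thm}

\begin{proof}
The condition is sufficient by Corollary~\ref{coro-existence}. It is necessary by
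Proposition~\ref{prop-obstruction} and Lemma~\ref{lem-symmetric}.
\end{proof}

\begin{coro}
Over any algebraically closed field of characteristic~$5$ there is a fusion
category with $16$ simple objects which has no lifting to any integral domain of
characteristic zero. No fusion category containing it has such a lifting either.
\end{coro}

\begin{proof}
Let $\cC$ be a categorification of~$R_3$, and suppose that it is a fusion
subcategory of a category~$\cE$ which has a lifting. By
Section~\ref{subsec-lifting}, the ring $\Gr(\cE)$ has a categorification in
characteristic zero. The simple objects corresponding to the basis of
$R_3 \subset \Gr(\cE)$ span a fusion subcategory of the latter. This contradicts
Theorem~\ref{thm-main}.
\end{proof}

\begin{Rem}
The categorification~$\cC$ of~$R_1$ given by Proposition~\ref{prop-reduction}
lifts by construction, and so does~$\cC^{\boxtimes 3}$. The functor~$G$ of
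Section~\ref{sec-gluing} is a surjective tensor functor from~$\cC^{\boxtimes 3}$
to a categorification of~$R_3$. Thus the existence of a lifting does not pass to
the target of a surjective tensor functor between fusion categories.
\end{Rem}

\begin{Rem}
Our construction depends on a coincidence which is particular to the prime~$5$:
the twist of~$\tau$ has order~$5$, while the quantum integers
in~\eqref{eq-units} remain invertible modulo~$5$. We do not know whether there
are fusion categories without a lifting in the other positive characteristics,
nor whether there are braided ones.
\end{Rem}

\end{document}
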